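\documentclass[10pt, letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\swapnumbers

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{nn}[theorem]{}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{C}P^{\infty}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\wh}{\mathrm{Wh}}
\newcommand{\hw}{\mathrm{hw}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\Cok}{\mathrm{Cok}}
\newcommand{\ch}{\mathrm{ch}}
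\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cores}{\mathrm{cor}}

\title[Splitting the Hatcher--Waldhausen map]{Splitting the Hatcher--Waldhausen map \\ a finite group approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Hatcher--Waldhausen map from $G/O$ to the stable space of smooth
$h$-cobordisms on a disc is injective on homotopy groups, that modulo torsion it is
multiplication by the order of $K_{4k}(\Z)$ in degree $4k$, and that it splits at a prime $p$
exactly when the Kummer--Vandiver conjecture holds for $p$. Along the way we identify the smooth
torsion of linear sphere bundles, at odd primes, with Soul\'e's cyclotomic elements.
\end{abstract}

\maketitle

\section{Introduction}
\label{INTRO}

\begin{nn}
Higher torsion invariants detect smooth bundles which are trivial as fibrations but not as
bundles of manifolds. They were constructed analytically by Bismut and Lott \cite{BL}, through
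Morse theory by Igusa and Klein \cite{Igusa}, and through homotopy theory by Dwyer, Weiss and
Williams \cite{DWW}. The real cohomology classes produced by these constructions have since been
compared \cite{BDKW}, \cite{Ohrt}, \cite{PZZ}.

The smooth torsion of \cite{DWW} is more than a cohomology class. For a bundle $E\to B$ it is a
map from $B$ to the homotopy fiber of $Q(E_{+})\to K(R)$, and it linearizes an obstruction which
lives in the homotopy fiber of $Q(E_{+})\to A(E)$. Badzioch, Dorabia{\l}a and Williams \cite{BDW}
rebuilt this invariant on Waldhausen's manifold approach. They wanted to make it computable, and they
expected it to carry more information than the real classes do. In this paper we find out what it
detects, before and after linearization, on the standard supply of exotic bundles.

That supply goes back to Hatcher. A vector bundle $\xi$ determines a family of handles with cores
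$D(\xi)$. A fiber homotopy trivialization of the sphere bundle of $\xi$ allows one to cancel these
handles against a constant handle, and the outcome is a bundle of $h$-cobordisms on a disc.
We will use the form given to this construction by Waldhausen \cite[\S3]{WalM1}. Let $\HH$ be the
stable space of smooth $h$-cobordisms on a disc, and let $G$ be the monoid of stable
self-equivalences of spheres. There is a map of fibration sequences
\begin{equation}
\label{MAIN_DIAG}
\vcenter{\xymatrix{
G/O \ar[r]^{b}\ar[d]_{\hw} & BO \ar[r]\ar[d] & BG\ar[d] \\
\HH \ar[r] & Q(S^{0}) \ar[r] & A(\ast)
}}
\end{equation}
and $\hw$ is the Hatcher--Waldhausen map. The homotopy groups of $G/O$ and of $\HH$ are finitely
generated \cite{Dwyer}. They have rank one in degrees $4k>0$ and are finite otherwise \cite{Borel}.

B\"okstedt \cite{Bok} proved that $\hw$ is a rational equivalence, and Igusa \cite{Igusa} detected
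Hatcher's bundles by their higher torsion. Integrally less has been known. B\"okstedt and Waldhausen
\cite{BW} showed that $\hw$ is an isomorphism on $\pi_{2}$. Rognes \cite{Rog2} showed that it is
$8$-connected at the prime $2$, and he constructed a $2$-adic map in the opposite direction.
At odd primes Rognes \cite{Rogodd} and Blumberg and Mandell \cite{BlM} analyzed $\HH$ by trace
methods and found in it an abstract copy of the cokernel of $J$. To our knowledge it has remained open
whether $\hw$ is injective on homotopy groups, whether it has a left inverse, and how divisible
Hatcher's bundles are. We answer these questions.
\end{nn}

\begin{theorem}
\label{MAIN}
\
\begin{enumerate}
\item The map $\hw\colon \pi_{n}(G/O)\to \pi_{n}\HH$ is injective for every $n$.
\item For $k\geq 1$ the induced map of infinite cyclic groups
$$\pi_{4k}(G/O)/\mathrm{torsion}\longrightarrow \pi_{4k}\HH/\mathrm{torsion}$$
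is multiplication by $\pm|K_{4k}(\Z)|$.
\item The $p$-completion of $\hw$ has a left homotopy inverse if and only if $p$ does not divide
the class number of the maximal real subfield of $\Q(e^{2\pi i/p})$.
\end{enumerate}
\end{theorem}

The Kummer--Vandiver conjecture asserts that every prime satisfies the condition in (3). The condition
holds for $p=2$, for all regular primes, and for all $p<2^{31}$ \cite{HHO}, so $G/O$ is a retract of
$\HH$ at these primes. We prove no new case of the conjecture. By (2) it is equivalent to a
statement about manifolds: up to elements of finite order, every stable bundle of $h$-cobordisms on a
disc over a sphere comes from Hatcher's construction. Part (1) shows that a class in
$\pi_{n}^{s}=\pi_{n+1}BG$ dies in $\pi_{n+1}A(\ast)/\pi^{s}_{n+1}$ only if it lies in the image of $J$.

The order of $K_{4k}(\Z)$ enters through an exact computation of smooth torsion with coefficients in
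$\Z$. For an oriented vector bundle $\xi$ over $S^{4k}$ let $\tau(\xi)$ be the torsion of the pair
$(D(\xi), S(\xi))$, see \ref{TORSION_DEF}. It lies in a group which agrees with $K_{4k+1}(\Z)$ up to finite
groups, and which for odd $p$ maps to the \'etale cohomology group $H^{1}(\Z[\frac1p]; \Z_{p}(2k+1))$.
The last group contains Soul\'e's cyclotomic element $z_{2k}$, whose definition we recall in \ref{ETALE}.

\begin{theorem}
\label{CYCLO}
Let $\xi$ generate $\pi_{4k}BU$, where $k\geq 1$. For every odd prime $p$ the image of $\tau(\xi)$ in
$H^{1}(\Z[\frac1p]; \Z_{p}(2k+1))$ is $\pm(1-p^{2k})^{-1}z_{2k}$.
\end{theorem}

Both theorems are proved by restricting maps to classifying spaces of finite $p$-groups, where
parametrized torsion is governed by $K_{1}$ of group rings. At a prime $p$ the space $G/O$ is the
product of $BSO$ and the cokernel of $J$. We probe the first factor with cyclic groups and obtain
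cyclotomic units. The second factor is invisible to the linearized torsion. We probe it with elementary
abelian groups, and find that the cyclotomic trace acts on units of Burnside rings by a logarithm
which preserves $p$-adic volume. This requires no knowledge of the stable homotopy groups of spheres.

Several of the ideas are borrowed. The passage from cyclotomic units to higher $K$-groups is due to
Soul\'e \cite{Soule}. It was applied to $A(\ast)$, using units of group rings, by B\"okstedt, Hsiang and Madsen
\cite{BHM}. The real counterpart of Theorem \ref{CYCLO} is the appearance of polylogarithms in the
torsion of circle bundles \cite{BL}, \cite{Igusa}; see \cite{BG} for its arithmetic interpretation.
Our logarithm is a relative of those of Oliver and Taylor \cite{Oliver} and of Rezk \cite{Rezk}.

\begin{nn}{\bf Organization of the paper.}
In Section \ref{TUBES} we recall the map $\hw$ and explain how handle decompositions compute its
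torsion. Section \ref{TRACE} lists what we need about the cyclotomic trace. In \S\ref{LOG} we derive
the formula for the logarithm, and in \S\ref{COKJ} we use it to split off the cokernel of $J$.
Theorem \ref{CYCLO} is proved in \S\ref{CYCLOTOMIC}. In \S\ref{LINEARIZATION} we compare $\HH$ with
$K(\Z)$, and in \S\ref{SPLITTING} we deduce Theorem \ref{MAIN}.
\end{nn}

\section{Rigid tubes}
\label{TUBES}

\begin{nn}{\bf Partitions.}
We use Waldhausen's model of $Q(S^{0})$ as it is presented in \cite[\S\S2--3]{BDW}. Let $X$ be a cube
of dimension $N$, which we are free to increase by stabilization. A partition is a codimension $0$
submanifold $M\subseteq X\times I$ which contains $M_{0}=X\times[0,\frac13]$ and agrees with $M_{0}$ near
the boundary of $X\times I$. We suppress the vector fields which serve to smooth corners.

Families of chains of partitions are the objects of a simplicial category, and we let $\QQ$ be the loop
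space of its stabilized realization. The morphisms are excisions. For pairs this means that there is a
morphism from $M\subseteq M'$ to $L\subseteq L'$ when $L\cap M'=M$ and $L\cup M'=L'$.
By construction, a family of pairs over $B$ gives a map $B\to \QQ$. A family of excisions gives a
homotopy of such maps. A family of triples $M\subseteq M'\subseteq M''$ gives a homotopy between the map of
$(M'', M)$ and the sum of the maps of $(M', M)$ and $(M'', M')$. The rule $(M', M)\mapsto M'/M$ defines a map
$a\colon \QQ\to A(\ast)$, which carries these homotopies to the ones given by equivalences and by
cofibration sequences.

Let $\Sph$ be the sphere spectrum, so that $A(\ast)=\Omega^{\infty}K(\Sph)$, and let $\wh$ be the cofiber of
the unit $\Sph\to K(\Sph)$.
\end{nn}

\begin{theorem}[Waldhausen \cite{WalM1}, \cite{WalM2}; see also \cite{WJR}]
We have $\QQ\simeq Q(S^{0})$, and $a$ is the infinite loop map given by the unit $\Sph\to K(\Sph)$.
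The unit is split injective, and the homotopy fiber $\Omega^{\infty+1}\wh$ of $a$ is equivalent to $\HH$.
\end{theorem}

\begin{nn}{\bf The map $\hw$.}
\label{HW}
Let $\xi\subseteq \R^{N}$ be a subspace of even dimension $d$. Its rigid tube $M_{\xi}$ is the partition
obtained by attaching to $M_{0}$ a tubular neighborhood of a small upper hemisphere in $\xi\times \R$.
Thus $M_{\xi}$ has one handle, with core $D(\xi)$, and $M_{\xi}/M_{0}\simeq S^{\xi}$.
The maps $\xi\mapsto (M_{\xi}, M_{0})$ give in the limit the middle column of (\ref{MAIN_DIAG})
\cite[\S3]{WalM1}. The right column is the inclusion of $1\times 1$ matrices
$BG=BGL_{1}(\Sph)\to A(\ast)$, and $\hw$ is the induced map of homotopy fibers. On any given finite skeleton
we may work with a fixed large even $d$.

Let $q\colon SG\to G/O$ be the projection. Extending (\ref{MAIN_DIAG}) to the left shows that
$\hw\circ q$ is, up to sign, the composition
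\begin{equation}
\label{UNITS}
SG\longrightarrow \Omega A(\ast)\longrightarrow \Omega^{\infty+1}\wh .
\end{equation}
\end{nn}

\begin{nn}{\bf Smooth torsion.}
\label{TORSION_DEF}
Let $W$ be the cofiber of the unit $\Sph\to K(\Z)$, and let $\lin\colon \HH\to \Omega^{\infty+1}W$ be induced by
$\Sph\to \Z$. The map from $BSG$ to $K(\Z)$ is canonically constant, since it factors through
$BSL_{1}(\Z)$. Hence (\ref{MAIN_DIAG}) gives a map
$$\tau\colon BSO\to \Omega^{\infty+1}W \qquad \text{with} \qquad \lin\circ \hw\simeq \tau\circ b .$$

To compute with $\tau$ fix a compact manifold $B$, and let $\Pi$ be the fundamental groupoid of the space of
maps $B\to \Omega^{\infty}W$. A local system $E$ of perfect complexes of abelian groups over $B$ defines an object
$[E]$ of $\Pi$. Quasi-isomorphisms give isomorphisms in $\Pi$, and a cofibration sequence $E'\to E\to E''$ gives an
isomorphism $[E]\cong [E']+[E'']$. For a family of pairs of partitions the $K$-theory class of $C_{\ast}(M', M)$
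comes with a lift to $\QQ$. We obtain a preferred isomorphism
$$s(M', M)\colon [C_{\ast}(M', M)]\longrightarrow 0 .$$
The properties of $\QQ$ recalled above show that $s$ is invariant under isotopies and excisions, and is additive
for triples.

An orientation of $\xi$ identifies $C_{\ast}(M_{\xi}, M_{0})$ with $\Z[d]\simeq C_{\ast}(M_{\R^{d}}, M_{0})$.
Up to a universal sign we then have
$$\tau(\xi)=s(M_{\xi}, M_{0})\circ s(M_{\R^{d}}, M_{0})^{-1}\in \mathrm{Aut}_{\Pi}(0)=[B, \Omega^{\infty+1}W].$$
This is the construction of \cite[\S\S6--7]{BDW}, carried out over $\Z$ for the pair $(D(\xi), S(\xi))$.

Let $\tilde B\to B$ be a finite covering. We call $(M', M)$ a \emph{family of $j$-handles indexed by $\tilde B$} if
$M'$ is obtained from $M$ by attaching, fiberwise over $B$, disjoint handles $D^{j}\times D(\nu_{x})$ for $x\in \tilde B$.
Here $\nu$ may be any vector bundle over $\tilde B$, but the cores are parametrized by a fixed disc. For such a family
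$C_{\ast}(M', M)\simeq \Z[\tilde B][j]$, where $\Z[\tilde B]$ is the permutation local system.
\end{nn}

\begin{lemma}
\label{HANDLES}
For a family of $j$-handles indexed by $\tilde B$ the isomorphism $s(M', M)$ depends only on $\tilde B$ and $j$.
Denote it by $s(\tilde B, j)$. It is additive for disjoint unions of coverings, and $s(\tilde B, j)+s(\tilde B, j+1)$ is the
isomorphism given by acyclicity of the cone of the identity of $\Z[\tilde B][j]$.
\end{lemma}

\begin{proof}
After an upward isotopy we can assume that the handles, together with short collars of their attaching regions
in $M$, are disjoint from $M_{0}$. By excision we can replace $M$ by the union of $M_{0}$ and these collars.
Each handle with its collar is an embedded disc. Shrinking these discs makes the embeddings linear, and then
orthogonal up to scale. The family is now determined by a fiberwise embedding of $\tilde B$ in $\R^{N+1}$,
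which gives the centers, and by a map from $\tilde B$ to the Stiefel manifold of $j$-frames in $\R^{N+1}$,
which gives the cores. For large $N$ these data are unique up to isotopy. All the steps preserve the identification of
the chain complex with $\Z[\tilde B][j]$, so the first claim follows.

The second claim is additivity of $s$. For the third, embed $\tilde B$ fiberwise in $X\times\{\frac13\}$ and attach to $M_{0}$ at
each of its points a translate of a fixed cancelling pair of handles of indices $j$ and $j+1$.
The result is isotopic to $M_{0}$, and we apply additivity again.
\end{proof}

\section{The cyclotomic trace}
\label{TRACE}

Fix a prime $p$. A subscript $p$ denotes $p$-completion, and $TC$ is always $p$-completed.
Let $P$ be the $p$-completion of the Thom spectrum $\CP_{-1}$. There is a cofibration sequence
$$\Sigma^{-2}\Sph_{p}\longrightarrow P\longrightarrow (\Sigma^{\infty}\CP_{+})_{p}$$
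in which the $0$-cell is attached by the Hopf map $\eta$. Let $F$ be the fiber of $K(\Sph)_{p}\to K(\Z)_{p}$.

\begin{theorem}
\label{TC}
\
\begin{enumerate}
\item {\rm (\cite{BHM})} $TC(\Sph)\simeq \Sph_{p}\vee \Sigma P$, where the first summand is the unit.
\item {\rm (\cite{Dundas})} The trace identifies $F$ with the fiber of $TC(\Sph)\to TC(\Z)$.
\item {\rm (\cite{HM}, \cite{Dundas})} The trace $\Z_{p}^{\times}=K_{1}(\Sph_{p})\to TC_{1}(\Sph_{p})=TC_{1}(\Sph)$ is onto.
\item {\rm (\cite{BM}; see \cite{Rogodd})} For odd $p$ the connective cover of $TC(\Z)$ is
$(j\vee \Sigma j\vee \Sigma^{3}ku)_{p}$. In particular it has a map to $\Sigma ku_{p}$ which is an isomorphism on
$\pi_{4k+1}$ for $k\geq 1$.
\item {\rm (\cite{Wal1}; see \cite{KR})} For odd $p$ we have $\pi_{i}F=0$ when $i<2p-2$, and the map $BSG\to \Omega^{\infty}F$
induces an isomorphism $\Z/p=\pi_{2p-2}BSG_{p}\cong \pi_{2p-2}F$.
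\end{enumerate}
\end{theorem}

\begin{nn}{\bf Two detecting maps.}
By \ref{TC}(1) the trace gives a map $K(\Sph_{p})\to \Sigma(\Sigma^{\infty}\CP_{+})_{p}$. Composing it with the collapse of $\CP$ to
a point, or with the class of the canonical line bundle, we get maps
$$\lambda\colon K(\Sph_{p})\to \Sigma\Sph_{p}, \qquad \kappa\colon K(\Sph_{p})\to \Sigma ku_{p}.$$
Both vanish on the unit. We use the same letters for the induced maps on $\wh$ and on $\HH$.
Let $\log\colon \Z_{p}^{\times}\to \Z_{p}$ be the logarithm, which vanishes on roots of unity.
\end{nn}

\begin{lemma}
\label{CONSTANT}
On $K_{1}(\Sph_{p})=\Z_{p}^{\times}$ we have $\lambda=c\cdot\log$, where $pc\in \Z_{p}^{\times}$.
\end{lemma}

\begin{proof}
Every homomorphism $\Z_{p}^{\times}\to \Z_{p}$ is a multiple of $\log$. By \ref{TC}(3) the image of ours is the image of
$\pi_{0}P\to \Z_{p}$, which is the kernel of multiplication by $\eta$. This is $\Z_{p}$ for odd $p$ and $2\Z_{2}$ for $p=2$.
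The image of $\log$ is $p\Z_{p}$ and $4\Z_{2}$ respectively.
\end{proof}

Let $\sigma\in \pi_{2}^{s}(\CP)$ be the bottom cell, and let $\sigma^{n}$ be its Pontryagin power, represented by the
multiplication map $(S^{2})^{n}\to \CP$. If $L$ is the canonical line bundle then $\langle \ch_{n}(L), \sigma^{n}\rangle=1$.

\begin{lemma}
\label{KUMMER}
Let $g\colon \Sigma^{\infty}\CP\to ku_{p}$ be a map, and for $n\geq 1$ put $d_{n}=g(\sigma^{n})\in \pi_{2n}ku_{p}=\Z_{p}$.
Then $d_{n+p-1}\equiv d_{n} \pmod p$.
\end{lemma}

\begin{proof}
On a finite skeleton $g$ is a $\Z_{p}$-linear combination of the classes $L^{i}-1$, and for such a class $d_{n}=i^{n}$.
\end{proof}

\section{The logarithm}
\label{LOG}

\begin{nn}{\bf Burnside rings.}
For a finite abelian $p$-group $\Gamma$ let $\BB(\Gamma)$ be the Burnside ring tensored with $\Z_{p}$. An element $x$
is determined by its marks $x(H)\in \Z_{p}$, which count fixed points of the subgroups $H\leq \Gamma$. All marks of $x$ are
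congruent modulo $p$, and $x$ is a unit if they are units. If $H$ is maximal among the subgroups with $x(H)\neq 0$
then $x(H)$ is divisible by $|\Gamma/H|$. The Segal conjecture \cite{Carlsson} identifies $\BB(\Gamma)$ with
$[\Sigma^{\infty}B\Gamma_{+}, \Sph_{p}]$. In particular $[B\Gamma, SG_{p}]$ is the group of those $u\in \BB(\Gamma)$ for which $u(1)=1$.

Let $\mathcal{C}_{\Gamma}$ be the $\infty$-category of functors from $B\Gamma$ to perfect $\Sph_{p}$-modules.
The canonical map $K(\mathcal{C}_{\Gamma})\to K(\Sph_{p})^{B\Gamma}$, followed by $\lambda$, gives a homomorphism
$$\lambda_{\Gamma}\colon K_{1}(\mathcal{C}_{\Gamma})\longrightarrow \BB(\Gamma).$$
It commutes with restriction along any homomorphism of groups. Since $\lambda$ is a map of spectra, it also takes
induction from a subgroup to the transfer (see \cite{BGS}).

An automorphism $f$ of an object of $\mathcal{C}_{\Gamma}$ has a class $[f]\in K_{1}(\mathcal{C}_{\Gamma})$. This applies to units
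of $\BB(\Gamma)$, which act on the constant functor $\Sph_{p}$, and to units of $\Z_{p}[\Gamma]$, which act on $\Sph_{p}[\Gamma]$.
Define
$$\Theta=\lambda\circ\hw\circ q\colon SG_{p}\longrightarrow \Omega^{\infty}_{0}\Sph_{p}.$$
By (\ref{UNITS}) this map sends $u\in [B\Gamma, SG_{p}]$ to $\pm\lambda_{\Gamma}[u]$, with a fixed sign.
\end{nn}

\begin{proposition}
\label{FORMULA}
Let $V$ be an elementary abelian $p$-group, let $u$ be a unit of $\BB(V)$, and let $H\leq V$. Then
$$\lambda_{V}[u](H)=c\Big(\log u(H)+\sum_{K}\big(\log u(K)-\log u(H)\big)\Big),$$
where $K$ runs over the subgroups of index $p$ in $H$.
\end{proposition}

\begin{proof}
Restricting to $H$ we can assume that $H=V$. Both sides are homomorphisms in $u$. The group of units is generated by
the scalars and by the elements $1+t[V/K]$ with $t\in \Z_{p}$ and $K\neq V$. Indeed, dividing by such elements we can
make the marks of $u$ equal to $1$ one at a time, starting from the largest subgroups. A scalar is pulled back from the
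trivial group, so for scalars the formula is Lemma \ref{CONSTANT}.

Let $u=1+t[V/K]$ and put $U=V/K$. The right hand side equals $c\log(1+pt)$ if $|U|=p$, and it is zero otherwise.
The unit $u$ is pulled back from $1+t[U]\in \BB(U)$. The endomorphism $[U]$ of $\Sph_{p}$ is the composition of the transfer
$\Sph_{p}\to \Sph_{p}[U]$ and the projection $\Sph_{p}[U]\to \Sph_{p}$. The composition in the other order is
$N_{U}=\sum_{g\in U}g$. Row and column operations give the usual identity $[1+fg]=[1+gf]$ in $K_{1}$.
Therefore the left hand side equals
$$\lambda_{U}[1+tN_{U}](U).$$

Assume first that $|U|>p$. If $U$ has $h$ subgroups $C$ of order $p$ then $N_{U}=1-h+\sum_{C}N_{C}$.
Put $y=p^{2}|U|^{-1}\log(1+t|U|)\in p^{2}\Z_{p}$. Since $N_{U}^{2}=|U|N_{U}$ we get
$$(1+tN_{U})^{p^{2}}=\exp(yN_{U})=\exp(y(1-h))\prod_{C}\exp(yN_{C}).$$
Each factor on the right lies in the group ring of a proper subgroup of $U$, so its class is induced from that subgroup.
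A transfer from a proper subgroup has mark zero at $U$. As $\Z_{p}$ is torsion free, the left hand side vanishes.

Assume now that $|U|=p$, and put $a=1+pt$. Embed $U$ in the cyclic group $\Gamma$ of order $p^{n}$ with generator $T$, so that
$U$ is generated by $T'=T^{p^{n-1}}$. The power series $(T^{a}-1)/(T-1)\in \Z_{p}[[T-1]]$ defines a unit $v$ of $\Z_{p}[\Gamma]$.
The ring $\Z_{p}[U]$ is commutative and local, so the restriction of $[v]$ to $U$ is the class of the norm of $v$. This norm is
$$\prod_{\zeta^{p^{n-1}}=1}\frac{(\zeta T)^{a}-1}{\zeta T-1}=\frac{(T')^{a}-1}{T'-1}=1+tN_{U}.$$
The last equality holds because both sides take the value $a$ at the trivial character and the value $1$ at the others.
Thus $x=\lambda_{U}[1+tN_{U}]$ is restricted from $\BB(\Gamma)$. In a $\Gamma$-set the points not fixed by $U$ lie in free orbits,
so $x(U)\equiv x(1)\pmod{p^{n}}$. This holds for all $n$, and so
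$$x(U)=x(1)=c\log\det(1+tN_{U})=c\log(1+pt). \qedhere$$
\end{proof}

\section{The cokernel of $J$}
\label{COKJ}

In this section all spaces are $p$-completed. Let $l$ be an integer which generates $\Z_{p}^{\times}$ topologically if $p$ is odd,
and let $l=3$ if $p=2$. Let $J$ be the fiber of $\psi^{l}/1\colon BO_{\otimes}\to BSpin_{\otimes}$.

\begin{theorem}[Sullivan, see {\cite[Ch.~V, VIII]{May}}; Hodgkin--Snaith \cite{HS}]
\label{SULLIVAN}
The unit map $SG\to BO_{\otimes}$ lifts to an $H$-map $e\colon SG\to J$ whose fiber $i\colon \Cok\to SG$ has the following properties.
\begin{enumerate}
\item The map $i$ has a left homotopy inverse $\rho$.
\item There is a map $\alpha\colon BSO\to G/O$ with $b\alpha\simeq \psi^{l}-1$ such that the product of $\alpha$ and $qi$ is an
equivalence $BSO\times \Cok\to G/O$.
\item The space $\Cok$ is $5$-connected and its reduced $K$-theory vanishes. In particular all maps from $\Cok$ to $BO$, $BSO$ or $J$
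are null homotopic.
\end{enumerate}
\end{theorem}

Adding $1$ identifies $\Omega^{\infty}_{0}\Sph_{p}$ with $SG$, so we can define $r_{\Cok}=\rho\circ(1+\lambda)\colon \HH\to \Cok$.

\begin{proposition}
\label{COKSPLIT}
For every prime $p$ the map $\theta=r_{\Cok}\circ\hw\circ qi\colon \Cok\to \Cok$ is a homotopy equivalence.
\end{proposition}

\begin{proof}
By \ref{SULLIVAN}(3) the map $(1+\Theta)\circ i\colon \Cok\to SG$ lifts to $\Cok$. Composing with $\rho$ we see that the lift is
$\theta$, that is $i\theta\simeq (1+\Theta)\circ i$.

Let $V$ be an elementary abelian $p$-group. We will show that $\theta$ is surjective on $[BV, \Cok]$. The map $i$ identifies this
set with the kernel of $e\colon [BV, SG]\to [BV, J]$. Write this kernel as $1+\II$ with $\II\subseteq \BB(V)$. We have just seen that
$\Theta(1+\II)\subseteq \II$, and we need to prove equality.

Let $\NN\subseteq \BB(V)$ be the ideal of elements whose marks vanish on all cyclic subgroups. The remaining marks embed $\NN$
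as a lattice in the vector space $\prod_{H}\Q_{p}$, where $H$ runs over the subgroups of rank at least $2$.

\emph{Step 1: $\II$ is a compact open subset of $\NN$.} The marks on cyclic subgroups form the character of the associated virtual
representation. By the Atiyah--Segal completion theorem $1+\NN$ is therefore the kernel of $[BV, SG]\to [BV, BO_{\otimes}]$. It follows that
$\II\subseteq \NN$, and that $e(1+\NN)$ lies in the image of $[BV, Spin]$. The last group is finite, because by the same theorem
$KO^{-1}(BV)$ is finite. So $1+\II$ has finite index in the finitely generated $\Z_{p}$-module $1+\NN$, and it is open and closed.

\emph{Step 2: $\Theta$ locally preserves Haar measure.} By Proposition \ref{FORMULA} we have $\Theta(u)=\pm\Lambda(\log u)$ on $1+\NN$,
where $\log$ is applied to each mark and $\Lambda$ is a linear map of $\prod_{H}\Q_{p}$. This linear map is triangular with respect to
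inclusion of subgroups. A group of rank $n\geq 2$ has $1+p+\dots+p^{n-1}$ subgroups of index $p$, so the corresponding diagonal entry is
$$-c\,(p+p^{2}+\dots+p^{n-1}).$$
By Lemma \ref{CONSTANT} this is a unit. Hence $\Lambda$ preserves Haar measure. The logarithm is locally an isometry on $\Z_{p}^{\times}$,
which proves the claim.

\emph{Step 3: $\Theta$ is injective on $1+\II$.} Suppose that $\Theta(u)=\Theta(u')$ and put $w=u/u'$. Since $\Lambda$ is invertible, all marks
of $w$ are roots of unity congruent to $1$ modulo $p$. For odd $p$ this gives $w=1$.

Let $p=2$, so that the marks of $w$ are $\pm1$. The automorphism $-1$ of a one-dimensional real representation with kernel $K$ defines
a unit of $\BB(V)$. Its marks are $-1$ on the subgroups of $K$ and $1$ on all other subgroups. Multiplying $w$ by such units, with $K=V$ allowed,
we obtain a unit $w'$ whose marks are $1$ on all subgroups of index at most $2$. If $H$ were maximal with $w'(H)\neq 1$, then $w'(H)-1=-2$
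would be divisible by $|V/H|\geq 4$. So $w'=1$. Thus $w$ comes from an automorphism of a real representation, and since $w(1)=1$ it lies in the
image of $[BV, SO]$. It follows that $u$ and $u'$ have the same image in $[BV, G/O]$, and $u=u'$ by \ref{SULLIVAN}(2).

By Steps 2 and 3 the compact subset $\Theta(1+\II)$ of $\II$ has the same measure as $\II$. By Step 1 its complement in $\II$ is open in $\NN$.
The complement is then empty, and so $\theta$ is surjective on $[BV, \Cok]$.

The mod $p$ cohomology of symmetric groups is detected on elementary abelian $p$-subgroups \cite{Quillen}. By the Barratt--Priddy--Quillen
theorem every nonzero class in $H^{\ast}(SG; \F_{p})$ is therefore detected by some map $BV\to SG$. The same holds for the retract $\Cok$.
If $f\colon BV\to \Cok$ detects a class $y$, we can write $f\simeq \theta f'$, and so $\theta^{\ast}y\neq 0$. Thus $\theta^{\ast}$ is injective.
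The groups $H^{n}(\Cok; \F_{p})$ are finite, so $\theta^{\ast}$ is an isomorphism. Since $\Cok$ is simply connected and $p$-complete, $\theta$ is an equivalence.
\end{proof}

\section{Cyclotomic elements}
\label{CYCLOTOMIC}

In this section and the next one $p$ is odd, $k\geq 1$, and $m=2k$.

\begin{nn}{\bf \'Etale cohomology.}
\label{ETALE}
Choose primitive $p^{n}$-th roots of unity $\zeta_{n}$ with $\zeta_{n+1}^{p}=\zeta_{n}$. Put $R=\Z[\frac1p]$ and $R_{n}=R[\zeta_{n}]$.
The units $\zeta_{n}-1$ are compatible under norms. Soul\'e's element \cite{Soule} is the class $z_{m}\in H^{1}(R; \Z_{p}(m+1))$ whose
reduction modulo $p^{n}$ is
$$\cores_{R_{n}/R}\big((\zeta_{n}-1)\cup \zeta_{n}^{\otimes m}\big).$$

For $A=R$ or $A=R_{j}$ there is a descent spectral sequence \cite{Thomason}, \cite{DF}
$$H^{s}(A; \Z/p^{n}(i))\Longrightarrow \pi_{2i-s}(L_{K(1)}K(A); \Z/p^{n}).$$
It is multiplicative, and it takes transfers to corestrictions. It is concentrated in degrees $s\leq 2$, so it identifies the odd homotopy
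groups with $H^{1}$.
\end{nn}

\begin{theorem}
\label{ARITH}
\
\begin{enumerate}
\item {\rm (Rost--Voevodsky \cite{Voe}, with \cite{DF}, \cite{Borel})} There are isomorphisms
\begin{gather*}
K_{2m+1}(\Z)\otimes\Z_{p}\cong \pi_{2m+1}L_{K(1)}K(R)\cong H^{1}(R; \Z_{p}(m+1))\cong \Z_{p}, \\
K_{2m}(\Z)\otimes \Z_{p}\cong H^{2}(R; \Z_{p}(m+1)).
\end{gather*}
\item {\rm (\cite[\S6]{BK}, based on \cite{MW})} The index of $\Z_{p}z_{m}$ in $H^{1}(R; \Z_{p}(m+1))$ is finite, and it equals the order of
$H^{2}(R; \Z_{p}(m+1))$.
\item {\rm (\cite{Kurihara})} The group $K_{4k}(\Z)\otimes \Z_{p}$ vanishes if $p-1$ divides $2k$. It vanishes for all $k\geq 1$ if and only if
the Kummer--Vandiver conjecture holds for $p$.
\item {\rm (\cite{DM}; see also \cite{BlM})} If the Kummer--Vandiver conjecture holds for $p$ then $\Sigma KO_{p}$ is a wedge summand of $L_{K(1)}K(R)$.
\end{enumerate}
\end{theorem}

Let $Y$ be the $K(1)$-localization of the cofiber of $\Sph\to K(R)$. The groups $\pi_{4k}$ and $\pi_{4k+1}$ of $L_{K(1)}\Sph$ vanish. Hence
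\begin{equation}
\label{Y}
\pi_{2m+1}Y=H^{1}(R; \Z_{p}(m+1)), \qquad H^{1}(R; \Z/p^{n}(m+1))\subseteq \pi_{2m+1}(Y; \Z/p^{n}).
\end{equation}
From now on we compose $\tau$ and $\lin$ with the map $W\to Y$. This is the map to \'etale cohomology meant in Theorem \ref{CYCLO}.

\begin{nn}{\bf Flat bundles.}
Let $C\subseteq S^{1}$ be the cyclic group of order $p^{n}$, with its standard generator $T$. For $1\leq j\leq n$ the character $T\mapsto \zeta_{j}$
gives a map of ring spectra $\chi_{j}\colon \Sigma^{\infty}BC_{+}\to K(R_{j})$. We multiply it by $\zeta_{j}-1\in K_{1}(R_{j})$, apply the transfer, and set
$$\varphi_{n}=\sum_{j=1}^{n}\tr_{R_{j}/R}\big((\zeta_{j}-1)\cdot\chi_{j}\big)\colon \Sigma^{\infty}BC_{+}\longrightarrow \Sigma^{-1}K(R).$$
\end{nn}

\begin{proposition}
\label{FLAT}
Let $B$ be a compact connected manifold with a map $(f_{1}, \dots, f_{r})\colon B\to (BC)^{r}$, and let $\xi$ be the associated sum of $r$ flat complex
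line bundles. Then in $[B, \Omega^{\infty+1}Y]$ we have
$$\tau(\xi)=\pm\sum_{i=1}^{r}\varphi_{n}\circ f_{i}+\mathrm{constant},$$
with a universal sign.
\end{proposition}

\begin{proof}
Relative to its boundary, the disc $D^{2}$ has a $C$-invariant handle decomposition. It consists of a central $0$-handle, a free orbit of radial
$1$-handles, and a free orbit of $2$-handles which fill the sectors between them. Its chain complex is
$$E_{1}=\big(\Z[C]\xrightarrow{\ T-1\ }\Z[C]\longrightarrow \Z\big).$$
Realize it by an invariant self-indexing Morse function, and add these functions over the $r$ coordinates. We obtain a handle decomposition of
$D(\C^{r})$ relative to its boundary, invariant under $\Gamma=C^{r}$, with chain complex $E=E_{1}^{\otimes r}$. The stabilizer of a handle is the product
of those factors of $\Gamma$ in which the handle has index $0$. It acts trivially on the core, so the cores can be parametrized equivariantly.

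Taking the fiberwise product with the normal disc of the tube we get a filtration of $(M_{\xi}, M_{0})$. Its $j$-th step is a family of $j$-handles,
indexed by the covering $\tilde B_{j}$ associated to the $\Gamma$-set of handles of index $j$. By additivity $s(M_{\xi}, M_{0})=\sum_{j}s(\tilde B_{j}, j)$.

The handles of positive index can be matched equivariantly in pairs. Take the first coordinate in which a handle has positive index, and use in that
coordinate the identity of $C$ to match $1$-handles with $2$-handles. Let $E'$ be the complex which has the same modules as $E$, and whose differential is
given by this matching. It is the sum of $\Z$ and of cones of identity maps. By Lemma \ref{HANDLES}, up to a constant, $\tau(\xi)$ is the image of the loop
$$[\Z]\cong [\Z[2r]]\cong [E]\cong \sum_{j}[\Z[\tilde B_{j}][j]]\cong [E']\cong [\Z].$$
This loop comes from the $K$-theory of the exact category of $\Z[\Gamma]$-lattices.

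After inverting $p$ it becomes an element of $K_{1}(R[\Gamma])=\prod_{\chi}R[\chi]^{\times}$. Here $\chi$ runs over Galois conjugacy classes of characters of
$\Gamma$, and we use the vanishing of $SK_{1}$ for rings of $S$-integers. The component of the trivial character contributes a constant map.
For $\chi\neq 1$ the complexes $E_{\chi}$ and $E'_{\chi}$ are acyclic. The $\chi$-component is the ratio of their Reidemeister torsions, which we compute in the basis
given by representatives of the orbits of handles. The torsion of $E'_{\chi}$ is $\pm 1$.

The complex $E_{\chi}$ is a tensor product of $r$ factors. A factor in which $\chi$ is trivial has Euler characteristic $1$. A factor in which $\chi$ sends $T$ to
$\zeta\neq 1$ is acyclic, with torsion $\zeta-1$ for a suitable sign convention. By the product formula the torsion of $E_{\chi}$ is $\pm(\zeta-1)$ if there is exactly one
factor of the second kind, and it is $\pm 1$ if there are more. The signs have order two, so they vanish in $Y$. The remaining terms are those of
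$\sum_{i}\varphi_{n}\circ f_{i}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CYCLO}]
Let $n\geq 2$, and let $\beta\in \pi_{2}^{s}(BC; \Z/p^{n})$ be the class given by the $2$-skeleton of $BC$. We normalize it so that it maps to the reduction of
$\sigma$ in $\CP$. Up to sign $\chi_{j}(\beta)$ is detected by $\zeta_{j}\in H^{0}(R_{j}; \Z/p^{n}(1))$. Since $\zeta_{j}=\zeta_{n}^{p^{n-j}}$, the class which detects
$\chi_{j}(\beta^{m})$ is the image of the generator $\zeta_{j}^{\otimes m}$ of $\Z/p^{j}(m)$ under the map
$$p^{m(n-j)}\colon \Z/p^{j}(m)\longrightarrow \Z/p^{n}(m).$$
Cup products and corestrictions are natural in the coefficients. In $H^{1}(R; \Z/p^{n}(m+1))$ we therefore have
\begin{equation}
\label{SUM}
\varphi_{n}(\beta^{m})=\sum_{j=1}^{n}p^{m(n-j)}z_{m}=(1-p^{m})^{-1}z_{m}.
\end{equation}

Take $r>m$, and restrict $\tau$ to a map $\Sigma^{\infty}(\CP)^{r}\to \Sigma^{-1}Y$. Consider a class $\sigma^{m_{1}}\times\dots\times\sigma^{m_{r}}$ with $\sum m_{i}=m$.
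Modulo $p^{n}$ it is the image of $\beta^{m_{1}}\times\dots\times \beta^{m_{r}}$, which is carried by a product of lens spaces. So Proposition \ref{FLAT} applies.
If two of the $m_{i}$ are positive then the projection of this class to each factor $BC$ is zero, and $\tau$ vanishes on it. Otherwise its value is given, up to the
universal sign, by (\ref{SUM}). This holds for every $n$. By (\ref{Y}) the values of $\tau$ on the integral classes are $0$ and
$\gamma=\pm(1-p^{m})^{-1}z_{m}$ respectively.

Let $t_{k}\in H^{4k}(BSO; \pi_{4k+1}Y\otimes \Q)$ be the pullback under $\tau$ of the fundamental class of the rationalized spectrum $\Sigma^{-1}Y$.
The classes $\sigma^{m_{1}}\times\dots\times\sigma^{m_{r}}$ span $H_{4k}(BU; \Q)$. We conclude that
\begin{equation}
\label{PRIMITIVE}
t_{k}|_{BU}=\gamma\cdot \ch_{m}.
\end{equation}
The class $\ch_{m}$ takes the value $\pm 1$ on a generator of $\pi_{4k}BU$, and $\pi_{4k+1}Y$ is torsion free. The theorem follows.
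\end{proof}

Let $j_{k}$ be the order of the image of the $J$-homomorphism in $\pi^{s}_{4k-1}$. Its $p$-adic valuation is $1+v_{p}(k)$ if $p-1$ divides $2k$, and is $0$ otherwise.

\begin{corollary}
\label{INDEX}
The image of $\lin\circ\hw\colon \pi_{4k}(G/O)_{p}\to \pi_{4k+1}Y$ has index equal to the $p$-part of $j_{k}\,|K_{4k}(\Z)|$.
\end{corollary}

\begin{proof}
The image of $\pi_{4k}(G/O)$ has index $j_{k}$ in $\pi_{4k}BSO$, and $\pi_{4k}BU\to \pi_{4k}BSO$ is an isomorphism at $p$.
Now apply Theorem \ref{CYCLO} and parts (1) and (2) of Theorem \ref{ARITH}.
\end{proof}

\section{Linearization}
\label{LINEARIZATION}

It remains to divide the index in Corollary \ref{INDEX} between the maps $\hw$ and $\lin$. The arguments in this section are close to those used to study
linearization in \cite{KR}, \cite{Rogodd} and \cite{BlM}.

\begin{proposition}
\label{NOTDIV}
If $p-1$ does not divide $2k$ then $\lin\colon \pi_{4k}\HH_{p}\to \pi_{4k+1}Y$ is onto.
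\end{proposition}

\begin{proof}
By \ref{TC}(2) and \ref{ARITH}(1) it is enough to show that $TC(\Sph)\to TC(\Z)$ is onto on $\pi_{2m+1}$.
The group $\F_{p}^{\times}\subseteq \Z_{p}^{\times}$ acts on the $p$-completed circle, and hence on the map $P\to (\Sigma^{\infty}\CP_{+})_{p}$. Both spectra split into $p-1$
summands, according to the complex dimension of cells modulo $p-1$. Since $m$ is even we have $m\not\equiv -1$, so the map is an equivalence on the summands which
correspond to $m$. We obtain a map $\Sigma^{\infty}\CP\to P$ which is a $p$-adic isomorphism on $H_{2n}$ for all $n\equiv m$, $n>0$.

Compose it with $P\to \Sigma^{-1}TC(\Sph)\to \Sigma^{-1}TC(\Z)$ and with the map of \ref{TC}(4). This gives a map $g\colon \Sigma^{\infty}\CP\to ku_{p}$, and it suffices to show that
$g(\sigma^{m})$ is a unit. By Lemma \ref{KUMMER} we can assume that $0<m<p-1$. In this case the Hurewicz image of $\sigma^{m}$ is $m!$ times a generator, and $m!$ is a unit.
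So $\sigma^{m}$ maps to a generator of $TC_{2m+1}(\Sph)/\mathrm{torsion}\cong \Z_{p}$. By \ref{TC}(2) and \ref{TC}(5) this group maps onto $TC_{2m+1}(\Z)$.
\end{proof}

\begin{proposition}
\label{DIV}
If $p-1$ divides $2k$ then $\kappa\circ\hw\circ\alpha\colon BSO_{p}\to BU_{p}$ is an isomorphism on $\pi_{4k}$.
\end{proposition}

\begin{proof}
We begin with $4k=2p-2$. Recall that $\pi_{2p-2}\Sph_{p}=\pi_{2p-1}\Sph_{p}=0$. The generator of $\pi_{2p-2}BSG_{p}$ comes from $BSO$, so by (\ref{MAIN_DIAG}) it maps to zero in
$K(\Sph)_{p}$. By \ref{TC}(5) the boundary map
$$\Z_{p}\cong \pi_{2p-1}K(\Z)_{p}\longrightarrow \pi_{2p-2}F\cong \Z/p$$
is then onto. It factors through $TC_{2p-1}(\Z)\cong \Z_{p}$. Thus the trace of $\Z$ is an isomorphism in degree $2p-1$, and the image of $TC_{2p-1}(\Sph)$ in $TC_{2p-1}(\Z)$ has index $p$.

Let $x\in \pi_{2p-1}\wh_{p}=\pi_{2p-1}K(\Sph)_{p}$ be the image of a generator under $\hw\circ \alpha$. By Corollary \ref{INDEX} and \ref{ARITH}(3) it linearizes to $p$ times a generator.
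Its trace therefore generates $TC_{2p-1}(\Sph)=\pi_{2p-2}P$ modulo torsion. The map $\pi_{2p-2}P\to \pi_{2p-2}ku_{p}$ is onto, since the obstruction to lifting $\sigma^{p-1}$ to $P$ lies in
$\pi_{2p-1}\Sph_{p}$. So $\kappa(x)$ is a generator.

For the general case let $f\colon BU\to BU_{p}$ be the composition of $\kappa\circ\hw\circ \alpha$ with realification. The stable cohomology group $H^{4k+1}(\wh; \Q_{p})$ has dimension one, and
by Corollary \ref{INDEX} it is spanned by the class pulled back from $Y$. Since $\kappa$ is a map of spectra, $(\kappa\circ\hw)^{\ast}\ch_{m}$ is a multiple of $b^{\ast}t_{k}$.
We have $b\alpha\simeq \psi^{l}-1$, so (\ref{PRIMITIVE}) gives $f^{\ast}\ch_{m}=d_{m}\ch_{m}$ for some scalar $d_{m}$. This scalar is both the degree of $f$ on $\pi_{2m}$ and the value of $f|_{\CP}$ on
$\sigma^{m}$. We have shown that $d_{p-1}$ is a unit. By Lemma \ref{KUMMER} so is $d_{m}$ whenever $p-1$ divides $m$.
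\end{proof}

\section{The splitting}
\label{SPLITTING}

\begin{proposition}
\label{BSOSPLIT}
Assume that $p=2$, or that $p$ is odd and the Kummer--Vandiver conjecture holds for $p$. Then there is a map $r_{BSO}\colon \HH_{p}\to BSO_{p}$ such that
$r_{BSO}\circ \hw\circ\alpha$ is a homotopy equivalence.
\end{proposition}

\begin{proof}
For odd $p$ the space $BSO_{p}$ is the product of its Adams summands. There is one summand for each even residue modulo $p-1$, and it carries the groups $\pi_{2m}$ with $m$ in that
residue class. For the residue $0$ we use $\kappa$ followed by the projection, and apply Proposition \ref{DIV}. For the other residues we use the map
$$\wh\longrightarrow K(\Sph)\longrightarrow L_{K(1)}K(R)\longrightarrow \Sigma KO_{p}$$
provided by \ref{ARITH}(4), again followed by the projection. Its last arrow is an isomorphism on $\pi_{4k+1}$ by \ref{ARITH}(1). Corollary \ref{INDEX} and \ref{ARITH}(3) show that the
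composition with $\hw\circ \alpha$ is an isomorphism on $\pi_{4k}$ whenever $p-1$ does not divide $2k$.

For $p=2$, Rognes \cite{Rog2} constructed a $9$-connected map from $\wh_{2}$ to the suspension of a spectrum with underlying space $(G/O)_{2}$. It gives a map $\HH_{2}\to (G/O)_{2}$, and we let
$r_{BSO}$ be its composition with the projection to $BSO_{2}$ from \ref{SULLIVAN}(2). The map $\hw$ is an isomorphism on $\pi_{2}$ \cite{BW}, \cite{Rog2}. So is then
$f=r_{BSO}\circ\hw\circ\alpha$, and $f^{\ast}w_{2}=w_{2}$.

Modulo decomposable classes we have $f^{\ast}w_{n+1}=a_{n}w_{n+1}$ for $n\geq 1$, where $a_{n}\in \F_{2}$, and $Sq^{i}w_{n+1}=\binom{n}{i}w_{n+i+1}$. Hence $a_{n}=a_{n+i}$ when $i$ is the largest power
of $2$ which divides $n$. Repeating this step leads from any $n$ to a power of $2$, and from $1$ to every power of $2$. Thus $a_{n}=a_{1}=1$ for all $n$. It follows that $f^{\ast}$ is an isomorphism on
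mod $2$ cohomology, and $f$ is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
Let $p$ be as in Proposition \ref{BSOSPLIT}, and consider the composition
$$BSO_{p}\times \Cok\simeq (G/O)_{p}\xrightarrow{\ \hw\ }\HH_{p}\xrightarrow{(r_{BSO},\, r_{\Cok})} BSO_{p}\times \Cok .$$
By \ref{SULLIVAN}(3) it acts on homotopy groups by a triangular matrix. The diagonal entries are isomorphisms by Propositions \ref{BSOSPLIT} and \ref{COKSPLIT}. So the composition is an equivalence,
and $\hw$ has a left inverse at $p$.

We check (2) one prime at a time. At $p=2$ the map $\hw$ splits, and $K_{4k}(\Z)$ has odd order \cite{RW}. If $p$ is odd and $p-1$ divides $2k$, then the index of $\hw$ is prime to $p$ by Proposition
\ref{DIV}, and so is $|K_{4k}(\Z)|$ by \ref{ARITH}(3). If $p-1$ does not divide $2k$ then $j_{k}$ is prime to $p$, and $\lin$ is an isomorphism modulo torsion by Proposition \ref{NOTDIV}. In this case the
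claim is Corollary \ref{INDEX}.

If $\hw$ has a left inverse at an odd prime $p$ then by (2) all the numbers $|K_{4k}(\Z)|$ are prime to $p$. By \ref{ARITH}(3) the Kummer--Vandiver conjecture holds for $p$. This completes the proof of (3).

Finally, (1) holds at $p=2$ by the splitting. For any odd $p$ the torsion subgroup of $\pi_{n}(G/O)_{p}$ is $\pi_{n}\Cok$. The map $\hw$ is injective on this subgroup by Proposition \ref{COKSPLIT}, and it is
injective modulo torsion by (2).
\end{proof}

\begin{remark}
The real torsion class of \cite[\S7]{BDW} defines a nonzero homomorphism $\pi_{4k}\HH\to \R$. Theorem \ref{MAIN}(2) determines its image: it is generated by the torsion of Hatcher's bundle, for a generator of
$\pi_{4k}(G/O)/\mathrm{torsion}$, divided by $|K_{4k}(\Z)|$. Together with Corollary \ref{INDEX} the theorem also shows that, up to a power of $2$, the image of $\pi_{4k+1}A(\ast)$ has index $j_{k}$ in $K_{4k+1}(\Z)$.
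\end{remark}

\begin{thebibliography}{99}

\bibitem{BDKW}
B.~Badzioch, W.~Dorabia{\l}a, J.~R. Klein, and B.~Williams.
\newblock Equivalence of higher torsion invariants.
\newblock {\em Adv. Math.}, 226:2192--2232, 2011.

\bibitem{BDW}
B.~Badzioch, W.~Dorabia{\l}a, and B.~Williams.
\newblock Smooth parametrized torsion: a manifold approach.
\newblock {\em Adv. Math.}, 221:660--680, 2009. Section numbers refer to the November 2007 version of arXiv:0711.1911.

\bibitem{BGS}
C.~Barwick, S.~Glasman, and J.~Shah.
\newblock Spectral Mackey functors and equivariant algebraic $K$-theory, II.
\newblock {\em Tunis. J. Math.}, 2:97--146, 2020.

\bibitem{BL}
J.-M. Bismut and J.~Lott.
\newblock Flat vector bundles, direct images and higher real analytic torsion.
\newblock {\em J. Amer. Math. Soc.}, 8:291--363, 1995.

\bibitem{BK}
S.~Bloch and K.~Kato.
\newblock $L$-functions and Tamagawa numbers of motives.
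\newblock In {\em The Grothendieck Festschrift, Vol.~I}, pages 333--400. Birkh\"auser, 1990.

\bibitem{BlM}
A.~J. Blumberg and M.~A. Mandell.
\newblock The homotopy groups of the algebraic $K$-theory of the sphere spectrum.
\newblock {\em Geom. Topol.}, 23:101--134, 2019.

\bibitem{Bok}
M.~B\"okstedt.
\newblock The rational homotopy type of $\Omega\mathrm{Wh}^{\mathrm{Diff}}(\ast)$.
\newblock In {\em Algebraic topology, Aarhus 1982}, Lecture Notes in Math. 1051, pages 25--37. Springer, 1984.

\bibitem{BHM}
M.~B\"okstedt, W.~C. Hsiang, and I.~Madsen.
\newblock The cyclotomic trace and algebraic $K$-theory of spaces.
\newblock {\em Invent. Math.}, 111:465--539, 1993.

\bibitem{BM}
M.~B\"okstedt and I.~Madsen.
\newblock Topological cyclic homology of the integers.
\newblock {\em Ast\'erisque}, 226:57--143, 1994.

\bibitem{BW}
M.~B\"okstedt and F.~Waldhausen.
\newblock The map $BSG\to A(\ast)\to QS^{0}$.
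\newblock In {\em Algebraic topology and algebraic $K$-theory}, Ann. of Math. Stud. 113, pages 418--431. Princeton Univ. Press, 1987.

\bibitem{Borel}
A.~Borel.
\newblock Stable real cohomology of arithmetic groups.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 7:235--272, 1974.

\bibitem{BG}
U.~Bunke and D.~Gepner.
\newblock Differential function spectra, the differential Becker--Gottlieb transfer, and applications to differential algebraic $K$-theory.
\newblock arXiv:1306.0247.

\bibitem{Carlsson}
G.~Carlsson.
\newblock Equivariant stable homotopy and Segal's Burnside ring conjecture.
\newblock {\em Ann. of Math. (2)}, 120:189--224, 1984.

\bibitem{Dundas}
B.~I. Dundas.
\newblock Relative $K$-theory and topological cyclic homology.
\newblock {\em Acta Math.}, 179:223--242, 1997.

\bibitem{Dwyer}
W.~G. Dwyer.
\newblock Twisted homological stability for general linear groups.
\newblock {\em Ann. of Math. (2)}, 111:239--251, 1980.

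\bibitem{DF}
W.~G. Dwyer and E.~M. Friedlander.
\newblock Algebraic and etale $K$-theory.
\newblock {\em Trans. Amer. Math. Soc.}, 292:247--280, 1985.

\bibitem{DM}
W.~G. Dwyer and S.~A. Mitchell.
\newblock On the $K$-theory spectrum of a ring of algebraic integers.
\newblock {\em $K$-Theory}, 14:201--263, 1998.

\bibitem{DWW}
W.~Dwyer, M.~Weiss, and B.~Williams.
\newblock A parametrized index theorem for the algebraic $K$-theory Euler class.
\newblock {\em Acta Math.}, 190:1--104, 2003.

\bibitem{HHO}
W.~Hart, D.~Harvey, and W.~Ong.
\newblock Irregular primes to two billion.
\newblock {\em Math. Comp.}, 86:3031--3049, 2017.

\bibitem{HM}
L.~Hesselholt and I.~Madsen.
\newblock On the $K$-theory of finite algebras over Witt vectors of perfect fields.
\newblock {\em Topology}, 36:29--101, 1997.

\bibitem{HS}
L.~Hodgkin and V.~Snaith.
\newblock The $K$-theory of some more well-known spaces.
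\newblock {\em Illinois J. Math.}, 22:270--278, 1978.

\bibitem{Igusa}
K.~Igusa.
\newblock {\em Higher Franz--Reidemeister torsion}.
\newblock AMS/IP Studies in Advanced Mathematics 31. Amer. Math. Soc., 2002.

\bibitem{KR}
J.~R. Klein and J.~Rognes.
\newblock The fiber of the linearization map $A(\ast)\to K(\Z)$.
\newblock {\em Topology}, 36:829--848, 1997.

\bibitem{Kurihara}
M.~Kurihara.
\newblock Some remarks on conjectures about cyclotomic fields and $K$-groups of $\Z$.
\newblock {\em Compositio Math.}, 81:223--236, 1992.

\bibitem{May}
J.~P. May, with contributions by F.~Quinn, N.~Ray, and J.~Tornehave.
\newblock {\em $E_{\infty}$ ring spaces and $E_{\infty}$ ring spectra}.
\newblock Lecture Notes in Math. 577. Springer, 1977.

\bibitem{MW}
B.~Mazur and A.~Wiles.
\newblock Class fields of abelian extensions of $\Q$.
\newblock {\em Invent. Math.}, 76:179--330, 1984.

\bibitem{Ohrt}
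C.~Ohrt.
\newblock Comparison of higher smooth torsion.
\newblock arXiv:1901.02481.

\bibitem{Oliver}
R.~Oliver.
\newblock {\em Whitehead groups of finite groups}.
\newblock London Math. Soc. Lecture Note Ser. 132. Cambridge Univ. Press, 1988.

\bibitem{PZZ}
M.~Puchol, Y.~Zhang, and J.~Zhu.
\newblock A comparison between the Bismut--Lott torsion and the Igusa--Klein torsion.
\newblock arXiv:2105.11985.

\bibitem{Quillen}
D.~Quillen.
\newblock The Adams conjecture.
\newblock {\em Topology}, 10:67--80, 1971.

\bibitem{Rezk}
C.~Rezk.
\newblock The units of a ring spectrum and a logarithmic cohomology operation.
\newblock {\em J. Amer. Math. Soc.}, 19:969--1014, 2006.

\bibitem{Rog2}
J.~Rognes.
\newblock Two-primary algebraic $K$-theory of pointed spaces.
\newblock {\em Topology}, 41:873--926, 2002.

\bibitem{Rogodd}
J.~Rognes.
\newblock The smooth Whitehead spectrum of a point at odd regular primes.
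\newblock {\em Geom. Topol.}, 7:155--184, 2003.

\bibitem{RW}
J.~Rognes and C.~Weibel.
\newblock Two-primary algebraic $K$-theory of rings of integers in number fields.
\newblock {\em J. Amer. Math. Soc.}, 13:1--54, 2000.

\bibitem{Soule}
C.~Soul\'e.
\newblock \'El\'ements cyclotomiques en $K$-th\'eorie.
\newblock {\em Ast\'erisque}, 147--148:225--257, 1987.

\bibitem{Thomason}
R.~W. Thomason.
\newblock Algebraic $K$-theory and \'etale cohomology.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 18:437--552, 1985.

\bibitem{Voe}
V.~Voevodsky.
\newblock On motivic cohomology with $\Z/l$-coefficients.
\newblock {\em Ann. of Math. (2)}, 174:401--438, 2011.

\bibitem{Wal1}
F.~Waldhausen.
\newblock Algebraic $K$-theory of topological spaces. I.
\newblock In {\em Algebraic and geometric topology, Part 1}, Proc. Sympos. Pure Math. 32, pages 35--60. Amer. Math. Soc., 1978.

\bibitem{WalM1}
F.~Waldhausen.
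\newblock Algebraic $K$-theory of spaces, a manifold approach.
\newblock In {\em Current trends in algebraic topology, Part 1}, CMS Conf. Proc. 2, pages 141--184. Amer. Math. Soc., 1982.

\bibitem{WalM2}
F.~Waldhausen.
\newblock Algebraic $K$-theory of spaces, concordance, and stable homotopy theory.
\newblock In {\em Algebraic topology and algebraic $K$-theory}, Ann. of Math. Stud. 113, pages 392--417. Princeton Univ. Press, 1987.

\bibitem{WJR}
F.~Waldhausen, B.~Jahren, and J.~Rognes.
\newblock {\em Spaces of PL manifolds and categories of simple maps}.
\newblock Ann. of Math. Stud. 186. Princeton Univ. Press, 2013.

\end{thebibliography}

\end{document}
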